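\documentclass{amsart}

\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\H{{\mathbb H}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\I{{\mathcal I}}
\def\M{{\mathcal M}}
\def\O{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\T{{\mathcal T}}
\def\V{{\mathcal V}}
\def\g{{\mathfrak g}}
\def\p{{\mathfrak p}}
\def\u{{\mathfrak u}}
\def\w{\omega}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\ghat{\hat{\g}}
\def\uhat{\hat{\u}}
\def\cGhat{\widehat{\cG}}
\def\Ghat{\widehat{\G}}
\def\Ct{\widetilde{C}}
\def\kbar{{\overline{k}}}
\def\Kbar{{\overline{K}}}
\def\Ql{{\Q_\ell}}
\def\Gm{{\mathbb{G}_m}}
\def\Hnab{H_{\mathrm{nab}}}
\def\dot{\bullet}
\def\ext{{\textstyle\bigwedge}}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Aut{\operatorname{Aut}}
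\newcommand\Der{\operatorname{Der}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Spec{\operatorname{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}

\begin{document}

\title[Non-abelian cohomology and the section conjecture]
{Non-Abelian Cohomology and the Section Conjecture for Curves with Two Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

In this paper we compute the non-abelian cohomology of Hain \cite{hain:nab} and
Kim \cite{kim:coho} for every family of projective curves of genus $\ge 2$ whose
moduli depend on at least two parameters. It is the set of rational points. Hain
\cite{hain:rat-pts} proved this for generic curves of genus $\ge 5$, using the
weight filtration and a presentation of the completed mapping class group. We
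use the Hodge filtration, and need no information about the fundamental group of
the base. It follows that Grothendieck's section conjecture holds for every
hyperbolic curve with at least two moduli. No arithmetic is involved: the field
of constants may be algebraically closed.

All fields have characteristic zero. Suppose that $K$ is a finitely generated
extension of a field $k$ and that $C$ is a hyperbolic curve over $K$. The {\em
variation} of $C$ is the least transcendence degree over $k$ of an extension of
$k$ in $\Kbar$ over which $C_\Kbar$ is defined. When $C$ is projective, it is
the rank of the Kodaira--Spencer map $\kappa:\Der(K/k)\to H^1(C,T_C)$.

Let $f:X\to S$ be a smooth projective family of connected curves of genus $\ge
2$ over a smooth connected complex variety. Its variation is that of its generic
fiber $C/\C(S)$. The rational points of $C$ extend over $S$, so they form the
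set $X(S)$ of algebraic sections of $f$. This set is finite when the variation
is positive, by the theorem of Manin and Grauert \cite{grauert}. Denote the
topological fundamental group of $S$ by $\G$, the unipotent completion over $\Q$
of the fundamental group of a fiber by $\cP$, and its Lie algebra by $\p$. For
each field $E$, the homotopy sequence of $f$ pushes out to an extension
\begin{equation}
\label{eqn:extn}
1 \to \cP(E) \to \Ghat_E \to \G \to 1.
\end{equation}
Let $\Hnab^1(\G,\cP)(E)$ be the set of $\cP(E)$-conjugacy classes of its
splittings. Each $x\in X(S)$ determines a splitting $\sigma_x$, up to conjugacy.

\begin{bigtheorem}
\label{thm:unipotent}
If $X\to S$ has variation $\ge 2$, then for every field $E$ the function
$$
X(S) \to \Hnab^1(\G,\cP)(E)
$$
is a bijection. Moreover, $H^0(\G,\p)=H^1(\G,\p)=0$ when $\G$ acts through any
$\sigma_x$.
\end{bigtheorem}

So there is no unipotent splitting at all when there is no rational point. As in
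Kim's program, the rational points are cut out at a finite stage of the lower
central series $L^\dot$ of $\cP$.

\begin{bigcorollary}
\label{cor:depth}
Under the same hypothesis, for each $m$ there is $n\ge m$ such that every
splitting of $\Ghat_\C/L^n\cP(\C)\to\G$ is conjugate modulo $L^m$ to some
$\sigma_x$.
\end{bigcorollary}

Now fix a non-empty set $\Sigma$ of primes, which may be the set of all primes.
For a hyperbolic curve $C/K$, let $\Delta$ be the maximal pro-$\Sigma$ quotient
of the \'etale fundamental group of $C_\Kbar$, and let
$$
1\to\Delta\to\Pi_C\to G_K\to 1
$$
be the corresponding quotient of the fundamental exact sequence.

\begin{bigtheorem}
\label{thm:section}
Suppose that $k$ is any field of characteristic zero, that $K/k$ is finitely
generated, and that $C/K$ is a hyperbolic curve of variation $\ge 2$.
\begin{enumerate}
\item If $C$ is projective, then
$$
C(K)\to\{\text{continuous sections of }\Pi_C\to G_K\}/
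\text{conjugation by }\Delta
$$
is a bijection.
\item In general, the image of each section lies in a decomposition group of a
unique $K$-rational point of the smooth completion of $C$.
\end{enumerate}
\end{bigtheorem}

The bound on the variation is sharp in both theorems. If $S$ is an affine curve
with $\chi(S)<0$, then $\G$ and the Galois group of $\C(S)$ are free. A family
of variation one over $S$ then has infinitely many classes of splittings in
either sense, but only finitely many rational points. Our results say nothing
about curves over number fields.

The proofs exploit the fact that a curve has coherent cohomological dimension
one. A splitting that respects the Hodge filtration determines a sheaf of
algebras with a Higgs field on $C$, whose Higgs complex has the same
hypercohomology as that of the base. Two independent directions in moduli give a
non-zero class of degree two. We show that this class is carried by a skyscraper
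sheaf, and its support is the rational point. The same method shows that an
arbitrary splitting degenerates to one that respects the Hodge filtration, and
that the limit is rigid. Earlier work, and the version of
Theorem~\ref{thm:unipotent} for weighted completions, are discussed in
Section~\ref{sec:relation}.

\section{Hodge Filtrations}
\label{sec:hodge}

In this section we put the Hodge theory of relative completion
\cite{hain:malcev} in the form that we need. Let $Y$ be a smooth connected
complex variety with base point $y$, and let $\H$ be a polarized variation of
$\Z$-Hodge structure over $Y$. The Zariski closure $R$ over $\C$ of its
monodromy group has semisimple identity component \cite[\S4.2]{deligne}. Let
$\cG$ be the completion of $\pi_1(Y,y)$ relative to $R$, and $\g$ its Lie
algebra. It is an extension of $R$ by a prounipotent group. Its finite
dimensional modules are the local systems whose composition factors are
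$R$-modules. The corresponding algebraic flat bundles with regular singularities
are associated to a flat $\cG$-torsor over $Y$.

Tensor products of pro-vector spaces will be completed, and their duals will be
continuous duals. An action of $\Gm$ on $\cG$ gives a decomposition
$\g=\prod_p\g^p$ and a filtration $F^p\g=\prod_{q\ge p}\g^q$. The elements of
$\cG$ whose orbits have a limit at $0\in\mathbb{A}^1$ form a subgroup $F^0\cG$
with Lie algebra $F^0\g$. A {\em graded} $\cG$-module is a
$\cG\rtimes\Gm$-module. It is filtered in the same way.

\begin{proposition}
\label{prop:hodge}
There are an action of $\Gm$ on $\cG$ and a reduction $\I_Y$ of the flat
$\cG$-torsor to $F^0\cG$, both natural for pointed morphisms, with the following
properties.
\begin{enumerate}
\item The connection form on $\I_Y$ takes values in $F^{-1}\g$. So each graded
$\cG$-module $V$ determines an algebraic flat bundle $(\V,\nabla)$, filtered by
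sub-bundles that satisfy Griffiths transversality.
\item If a $\cG$-module underlies an admissible variation of mixed Hodge
structure, then Deligne's splitting of its Hodge filtration at $y$ makes it a
graded module, and the filtration in (1) is the Hodge filtration.
\item If $\H=0$, the grading of $H_1(\g)=H_1(Y,\C)$ is Deligne's splitting of
its Hodge filtration.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf{V}$ be the tannakian category of admissible, graded polarizable
variations of $\Q$-mixed Hodge structure over $Y$ whose complex local systems
are $\cG$-modules. Let $\T$ be its group at $y$, and $\M$ the group of the
subcategory of constant variations, both taken over $\C$. The base point splits
$\T\to\M$. We first recall why
\begin{equation}
\label{eqn:semidirect}
\T=\cG\rtimes\M.
\end{equation}
This is essentially the theorem of D'Addezio and Esnault \cite{daddezio-esnault};
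see also \cite{jacobsen}.

Every finite dimensional $\cG$-module embeds in the complexification of an
object of $\mathsf{V}$. Indeed, by induction on length, it embeds in an
extension of $V''_\C$ by $V'_\C$, where $V'$ and $V''$ are in $\mathsf{V}$. Set
$B=H^1(Y,\Hom(V'',V'))$. Saito's theory \cite{saito} and the vanishing of
$\Ext^2$ for mixed Hodge structures imply that the universal extension $V$ of
$B\otimes V''$ by $V'$ underlies an object of $\mathsf{V}$. Every extension of
$V''_\C$ by $V'_\C$ is a pullback of $V_\C$, so it embeds in $V_\C\oplus
V''_\C$. Thus $\cG\to\T$ is a closed immersion.

The image lies in the kernel of $\T\to\M$. Conversely, by the theorem of the
fixed part, this kernel fixes every $\cG$-invariant vector in every object of
$\mathsf{V}$. The characters of $\cG$ have finite order, so Chevalley's theorem
implies that the image of $\cG$ in each representation is the stabilizer of a
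tensor. This proves (\ref{eqn:semidirect}).

Deligne's splitting of the Hodge filtration is a cocharacter $\mu$ of $\M$. It
acts on $\cG$ by conjugation. The functor that takes a variation to its
algebraic vector bundle and Hodge filtration is a filtered fiber functor, so it
is split by a cocharacter, fpqc locally on $Y$ \cite{ziegler}. In each algebraic
quotient of $\T$, the conjugacy class of this cocharacter is locally constant,
and at $y$ it is the class of $\mu$. The filtered tensor isomorphisms from the
fiber at $y$ to this functor therefore form a torsor under $F^0\cG\rtimes
F^0\M$. Let $\I_Y$ consist of those that are the identity on constant
variations. Then (2) holds by construction, and (1) follows from Griffiths
transversality for the objects of $\mathsf{V}$. For (3), apply (2) to the
universal extension of $H^1(Y)$ by $\Q$.
\end{proof}

The reduction of the connection form modulo $F^0\g$ is the {\em Higgs field}.
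Set $K=\C(Y)$ and choose a point $\iota\in\I_Y(\Kbar)$ over the generic point of
$Y$. At $\iota$, the Higgs field is a linear map
$$
\theta:\Der(\Kbar/\C)\to\g^{-1}\otimes\Kbar.
$$
Its values commute because the connection is flat. For a graded module $V$, the
point $\iota$ identifies the geometric generic fiber of $\Gr_F\V$ with
$V\otimes\Kbar$, and $\Gr_F\nabla$ with the action of $\theta$.

\begin{lemma}
\label{lem:positive}
Suppose that $V$ is a finite dimensional graded $\cG$-module with degrees $\le
0$, and that $c:\cG\to V$ is a cocycle that is homogeneous of degree $p\ge 1$.
If $dc\circ\theta=0$, then $c$ is a coboundary.
\end{lemma}

\begin{proof}
The cocycle defines a graded extension of $\C$, placed in degree $p$, by $V$. In
the associated flat bundle, $F^p$ is a line bundle complementary to $\V$. The
hypothesis says that $\Gr_F\nabla$ vanishes on it. It is therefore horizontal,
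and it splits the extension.
\end{proof}

\section{Higgs Algebras}
\label{sec:higgs}

\subsection{Cohomology}

This section is purely algebraic. Suppose that $C$ is a smooth, projective,
geometrically connected curve of genus $\ge 2$ over a field $K$, with canonical
sheaf $\w$. Fix a finite dimensional $K$-vector space $\Omega$ and an extension
$$
0\to\Omega\otimes\O_C\to\E\to\w\to 0
$$
whose class $\kappa:\Omega^\ast\to H^1(C,T_C)$ is {\em injective}.

A {\em Higgs algebra} is a commutative, quasi-coherent, graded $\O_C$-algebra
$\A=\bigoplus_{n\ge0}\A_n$ with an $\O_C$-linear derivation
$\theta:\A\to\A\otimes\E$ of degree $-1$ satisfying $\theta\wedge\theta=0$. It
is {\em acyclic} if the natural map
\begin{equation}
\label{eqn:acyclic}
K\to R\G(C,\A\to\A\otimes\w)
\end{equation}
is a quasi-isomorphism. This means that $R\G(C,\A_0)=K$, and that
$\A_n\to\A_{n-1}\otimes\w$ induces an isomorphism on cohomology for all $n\ge
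1$. Since $\w$ is globally generated, $\A_1\to\A_0\otimes\w$ is then surjective.

Suppose that $\A$ is acyclic. Its Higgs complex is the sum of the complexes
$$
\F_n=\big[\A_n\to\A_{n-1}\otimes\E\to\A_{n-2}\otimes\ext^2\E\to\cdots\big],
$$
which begin in degree $0$. Filtering $\ext^\dot\E$ by powers of $\Omega$ and
using (\ref{eqn:acyclic}), we find that the natural map
\begin{equation}
\label{eqn:hyper}
\ext^n\Omega[-n]\to R\G(C,\F_n)
\end{equation}
is a quasi-isomorphism. Since $C$ is a curve, there are exact sequences
\begin{equation}
\label{eqn:ses}
0\to H^1(C,\cH^{j-1}\F_n)\to\H^j(C,\F_n)\to H^0(C,\cH^j\F_n)\to 0.
\end{equation}
Set $\Ct=\Spec_C\A_0$ and
$$
\cQ=\cH^1\F_1=\operatorname{coker}(\A_1\to\A_0\otimes\E).
$$
This is an $\A_0$-module generated by $\Omega$, and
$\cH^n\F_n=\ext^n_{\A_0}\cQ$.

\subsection{One parameter}

Suppose that $\Omega$ is spanned by one vector $\alpha$. The next two lemmas
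involve only $\A_0$, $\A_1$ and $\theta:\A_1\to\A_0\otimes\E$, and they use
acyclicity only in degrees $n\le 1$. Write $\cQ=\O_Z\,\alpha$, where $Z$ is a
closed subscheme of $\Ct$.

\begin{lemma}
\label{lem:one}
The scheme $Z$ is either empty or isomorphic to $\Spec K$.
\end{lemma}

\begin{proof}
By (\ref{eqn:hyper}) and (\ref{eqn:ses}), $H^0(Z,\O_Z)$ has dimension $\le 1$.
So it suffices to show that $Z$ is affine.

Since the extension does not split, every quotient bundle of $\E$ has positive
degree. Thus $\E$ is ample \cite{hartshorne}, and the open subset $U$ of
$\P(\E)$ where the section $\alpha$ of $\O(1)$ does not vanish is affine. The
surjection $\E|_Z\to\cQ$ defines a $C$-morphism $Z\to U$. This morphism is
affine because $Z$ is affine over $C$. Hence $Z$ is affine.
\end{proof}

\begin{lemma}
\label{lem:symmetry}
Suppose that $\mathbb{G}_a$ acts on $(\A_0,\A_1,\theta)$ over $C$, with
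infinitesimal generator $N$. Then it is impossible that, locally on $C$, there
is a section $h$ of $\A_0$ with $Nh=1$.
\end{lemma}

\begin{proof}
Suppose that there is. By Lemma~\ref{lem:slice}, $N$ acts surjectively on the
equivariant $\A_0$-modules $\cQ$ and $\cH^0\F_1$. Since $\dim_K\cQ\le 1$ and $N$
kills $\alpha$, it follows that $\cQ=0$. So $H^1(C,\cH^0\F_1)=\Omega$. The
functor $H^1(C,-)$ is right exact, so $N$ acts surjectively on $\Omega$. But it
acts as zero.
\end{proof}

\subsection{Two parameters}

Now suppose that $\dim\Omega=2$. We will need first order deformations, so let
$D$ be either $K$ or $K[\e]/(\e^2)$. By an acyclic Higgs algebra over $D$ we
mean one that is flat over $D$, has a $D$-linear Higgs field, and is acyclic
modulo $\e$. Then (\ref{eqn:hyper}) holds with $\Omega_D=\Omega\otimes_KD$ in
place of $\Omega$. An {\em augmentation} of a sheaf of $\O_C\otimes D$-algebras
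is a $D$-algebra homomorphism $z$ to $D$ from its stalk at a closed point. It
restricts to a point $x\in C(D)$.

\begin{proposition}
\label{prop:two}
If $\A$ is an acyclic Higgs algebra over $D$, then
\begin{enumerate}
\item $\cH^j\F_n=0$ whenever $j\ge 1$ and $j\neq n$;
\item $\cQ$ is a skyscraper sheaf, $\Omega_D\to\cQ$ is an isomorphism, and
$\A_0$ acts on $\cQ$ through an augmentation $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $\cQ$ vanishes at the generic point $\eta$ of $C$. For this
we may assume that $D=K$. If $\cQ_\eta\neq0$, there is a point of $\Ct$ over
$\eta$, with residue field $K''$ say, at which the fiber of $\cQ$ is non-zero.
Choose a non-zero linear form on this fiber. It restricts to a non-zero linear
form $u$ on $\Omega\otimes K''$. After scaling, $u$ is defined over a subfield
$K'=K(a)$ of $K''$, where $a$ is the ratio of its two coordinates.

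Extend scalars to $K'$ and push $\E$ out along $u$. Since $\kappa(u)\neq0$,
Lemma~\ref{lem:one} applies to the resulting acyclic Higgs algebra. Our
$K''$-point lies in its scheme $Z$, so it is defined over $K'$. Thus
$K(C)\subseteq K'$, which contradicts L\"uroth's theorem.

Therefore $\A_{1,\eta}\to\A_{0,\eta}\otimes\E_\eta$ is surjective. In a basis of
$\E_\eta$, the Higgs field is given by three commuting, locally nilpotent
derivations $\theta_i$ of $\A_\eta$, and there are elements $h_j$ with
$\theta_ih_j=\delta_{ij}$. By Lemma~\ref{lem:slice}, the Higgs complex is exact
at $\eta$ in positive degrees. So $\cH^j\F_n$ is a torsion sheaf on $C$ for all
$j\ge 1$. A torsion sheaf has no $H^1$, and it vanishes if it has no sections.
Now (\ref{eqn:hyper}) and (\ref{eqn:ses}) give (1). They also show that
$$
\Omega_D\to H^0(C,\cQ)\ \text{ is surjective,}\qquad
\ext^2\Omega_D\to H^0(C,\ext^2_{\A_0}\cQ)\ \text{ is bijective.}
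$$
The wedge pairing on $\Omega_D$ is perfect and factors through $H^0(C,\cQ)$. So
the first map is bijective as well. The sheaf $\ext^2_{\A_0}\cQ$ is free of rank
one over $D$. It is therefore supported at one point, and $\A_0$ acts on it
through an augmentation $z$. Since the pairing is perfect and $\A_0$-bilinear,
the same is true of $\cQ$.
\end{proof}

\subsection{Connections}

Suppose that $K$ has transcendence degree two over a subfield $k$, that
$\Omega=\Omega^1_{K/k}$, and that $\E=\Omega^1_{C/k}$. Then $\kappa$ is the
Kodaira--Spencer map, which we continue to assume is injective. Let $\A$ be a
commutative, quasi-coherent $\O_C\otimes D$-algebra with a multiplicative
filtration $\A=F^0\supseteq F^1\supseteq\cdots$ by ideals. Let
$\nabla:\A\to\A\otimes\Omega^1_{C/k}$ be an integrable connection which is a
derivation, kills $\e$, and satisfies Griffiths transversality. An augmentation
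$z$ over $x\in C(D)$ is {\em horizontal} if the induced map $x^\ast\A\to D$ is.

\begin{theorem}
\label{thm:point}
If $(\Gr_F\A,\Gr_F\nabla)$ is an acyclic Higgs algebra over $D$, then $\A$ has
exactly one horizontal augmentation that vanishes on $F^1$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:two} to $\Gr_F\A$. It gives an augmentation $z$ of
$\A_0=\A/F^1$ over a point $x$. We work with stalks at the support of $\cQ$. The
quotient of the differential graded algebra $\A\otimes\Omega^\dot_{C/k}$ by the
differential ideal generated by $F^1$ is
$$
\A_0\xrightarrow{\ d\ }\cQ\xrightarrow{\ d\ }\ext^2_{\A_0}\cQ.
$$
If $h\in\ker z$ and $\alpha\in\cQ$, then $h\alpha=0$ and $h\,d\alpha=0$. Hence
$$
dh\wedge\alpha=d(h\alpha)-h\,d\alpha=0.
$$
The wedge pairing on $\cQ$ is perfect, so $dh=0$. We may thus divide by $\ker
z$. The result is a homomorphism of differential graded algebras
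$$
\A\otimes\Omega^\dot_{C/k}\to\Omega^\dot_{K/k}\otimes_KD
$$
that extends $z$. On $\O_C$ it is evaluation at $x$, so on $\Omega^\dot_{C/k}$
it is $x^\ast$. It commutes with the differentials, which says that $z$ is
horizontal.

Conversely, let $z'$ be a horizontal augmentation over $x'$ that vanishes on
$F^1$. Then $z'\otimes x'^\ast$ induces a $z'$-semilinear map $\cQ\to\Omega_D$
that is the identity on $\Omega_D$. This forces $z'=z$.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Setup}

Let $f:X\to S$ be as in the introduction, with compatible base points. Until
Section~\ref{sec:proof} the coefficient field is $\C$. Let $\cG$ and $\cGhat$ be
the completions of $\G$ and $\pi_1(X)$ relative to the Zariski closure $R$ of
the monodromy group of $H=H_1(\cP)$. Denote their Lie algebras by $\g$ and
$\ghat$, and those of their prounipotent radicals by $\u$ and $\uhat$.

We use three standard facts about $\cP$ \cite{labute,papadima-yuzvinsky}. The
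graded Lie algebra $\Gr_L\p$ is generated by $H$, with the one relation
$\sum[a_i,b_i]=0$. The center of $\cP$ is trivial. The ring $H^\dot(\cP,\C)$ is
the cohomology ring of the fiber.

Relative completion is right exact, and the composite $\cP\to\cGhat\to\Aut\p$ is
injective. So, as in \cite[\S5]{hain:nab}, the sequence
$$
1\to\cP\to\cGhat\to\cG\to1
$$
is exact. By the universal property of $\cG$, its sections correspond to the
splittings of (\ref{eqn:extn}). Proposition~\ref{prop:hodge} gives compatible
actions of $\Gm$ on the three groups. The degrees of $H$ are $0$ and $-1$. So
$\p=\prod_{j\ge0}\p^{-j}$, where $\p^{-j}\subseteq L^j\p$ for $j\ge1$. The
relation has degree $-1$, so $\p^0$ is a completed free Lie algebra. In
particular, {\em commuting elements of $\p^0$ are linearly dependent}, over any
extension of $\C$.

Set $K=\C(S)$ and $C=X_K$. Fix a point $\iota\in\I_S(\Kbar)$ over the generic
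point, and let $\theta$ be the Higgs field of $S$ at $\iota$. We omit extensions
of scalars to $\Kbar$ from the notation. The fiber of $\I_X\to\I_S$ over $\iota$
is a torsor $\Ct\to C_\Kbar$ under $\cP^0=\exp\p^0$. The Higgs field of $X$
restricts to a $\cP^0$-invariant element
$$
\hat\theta\in H^0(\Ct,\Omega^1_{C/\C})\otimes\ghat^{-1}
$$
that lifts $\theta$. Its image $\bar\theta$ in $H^0(\Ct,\w)\otimes\ghat^{-1}$
takes values in $\p^{-1}$. So each $\cP$-module $V$ determines a bundle
$\V=\Ct\times^{\cP^0}V$ on $C_\Kbar$ with a Higgs field
$\bar\theta:\V\to\V\otimes\w$.

Let $\B$ be the sheaf of algebras obtained in this way from the left regular
representation $\O(\cP)$. It is the sheaf of functions on
$\Ct\times\exp\p^{<0}$. It is graded and is free over $\B_0=\O_{\Ct}$. We have
$\B_1=\B_0\otimes(\p^{-1})^\ast$, and its Higgs field is contraction with
$\bar\theta$.

\begin{lemma}
\label{lem:acyclic}
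The map $\Kbar\to R\G(C_\Kbar,\B\to\B\otimes\w)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The functor $V\mapsto\V$ is an exact tensor functor. It therefore induces maps
\begin{equation}
\label{eqn:comparison}
H^\dot(\cP,V)\to\H^\dot(C_\Kbar,\V\to\V\otimes\w)
\end{equation}
that are compatible with products and connecting homomorphisms.

Suppose first that $V$ is trivial. Over any point of the flat $\cG$-torsor of
$S$ there is a flat $\cP$-torsor on the corresponding fiber of $f$. Its
abelianization defines a map from $H^\ast=H^1(\cP)$ to the first de~Rham
cohomology of that fiber. This map is the isomorphism given by the chosen point
of the $\cG$-torsor. That is clear for points given by paths in $S$, and such
points are Zariski dense. At $\iota$ this isomorphism identifies the Hodge
filtrations, and (\ref{eqn:comparison}) in degree one is its associated graded.
So (\ref{eqn:comparison}) is bijective in degree one. It is bijective in degree
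two because both sides are one dimensional and spanned by cup products. Both
sides vanish in higher degrees.

The five lemma and passage to direct limits show that (\ref{eqn:comparison}) is
bijective for all $V$. Now take $V=\O(\cP)$, whose only cohomology is the
constants.
\end{proof}

\begin{lemma}
\label{lem:commute}
Suppose that $u\in\Der(\Kbar/\C)$ satisfies $\kappa(u)\neq0$, and that
$\beta\in\ghat^{-1}$ lifts $\theta(u)$. Then no non-zero $N\in\p^0$ commutes
with $\beta$.
\end{lemma}

\begin{proof}
Push $\Omega^1_{C/\C}$ out along $u$ to obtain a non-split extension $\E$ of
$\w$ by $\O\alpha$. The difference $\hat\theta-\alpha\otimes\beta$, regarded as
a section of $\E$, takes values in $\p^{-1}$. It defines a lift
$\B_1\to\B_0\otimes\E$ of $\bar\theta$. If $[N,\beta]=0$, this lift is
equivariant for the one-parameter subgroup generated by $N$, which acts on $\Ct$
and on $\p^{-1}$. The torsor $\Ct$ is trivial over affine open sets. So if
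$N\neq0$, there is locally a function $h$ on $\Ct$ with $Nh=1$. In view of
Lemma~\ref{lem:acyclic}, this contradicts Lemma~\ref{lem:symmetry}.
\end{proof}

\subsection{Sections}

Choose a $\Gm$-stable Levi subgroup $R$ of $\cGhat$, and use its image as a Levi
subgroup of $\cG$. Every section of $\cGhat\to\cG$ is $\cP$-conjugate to one
that is the identity on $R$. Call such a section {\em normalized}. Normalized
sections correspond to $R$-equivariant Lie algebra sections of $\uhat\to\u$. The
derivative of a normalized section $\sigma$ is the sum
$$
\sigma=\sum_p\sigma^p
$$
of its homogeneous components, where $\sigma^p$ raises degrees by $p$. The sum
is finite modulo each $L^n\p$, and each term is $R$-equivariant. When $p\neq0$,
the map $\sigma^p$ takes values in $\p$ and vanishes on the Lie algebra of $R$.

\begin{proposition}
\label{prop:sign}
If the variation is $\ge2$ and $\sigma$ is normalized, then $\sigma^p=0$ for all
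$p>0$.
\end{proposition}

\begin{proof}
Since $\p$ has no positive degrees, we can write
$$
\sigma\theta(u)=N_u+\beta_u+(\text{terms of degree}\le-2),
$$
where $N_u=\sigma^1\theta(u)\in\p^0$ and $\beta_u\in\ghat^{-1}$ lifts
$\theta(u)$. These elements commute for varying $u$. In degrees $0$ and $-1$
this says that
$$
[N_u,N_v]=0\quad\text{and}\quad[N_u,\beta_v]+[\beta_u,N_v]=0.
$$
The first equation implies that $u\mapsto N_u$ has rank $\le1$. Since $\kappa$
has rank $\ge2$, there is $u$ with $N_u=0$ and $\kappa(u)\neq0$. The second
equation and Lemma~\ref{lem:commute} now give $N_v=0$ for all $v$. Thus
$\sigma^p\circ\theta=0$ for all $p>0$.

Suppose inductively that the $\sigma^p$ with $p>0$ take values in $L^n\p$. Set
$V=L^n\p/L^{n+1}\p$, on which $\uhat$ acts trivially. For $a,b\in\u$,
$$
\sigma[a,b]\equiv[\sigma^{\le0}a,\sigma^{\le0}b]\mod L^{n+1}\p,
$$
and the right-hand side has no components of positive degree. So for $p>0$, the
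map $\sigma^p$ induces an element of $\Hom_R(H_1(\u),V)=H^1(\cG,V)$. This
element is zero by Lemma~\ref{lem:positive}. Hence $\sigma^p$ takes values in
$L^{n+1}\p$.
\end{proof}

A similar argument will control centralizers and ramification.

\begin{proposition}
\label{prop:class}
Suppose that the variation is $\ge1$. If the conjugacy class of
$\gamma\in\cP(\C)$ is fixed by $\G$, then $\gamma$ has trivial image in $H$.
\end{proposition}

\begin{proof}
Suppose not. Complex conjugation preserves the hypothesis and interchanges the
two graded pieces of $H$. So we may assume that the degree $0$ component $N$ of
$\log\gamma$ is non-zero.

The centralizer of $\gamma$ in $\cGhat$ surjects onto $\cG$, as its image
contains that of $\G$. Choose $u$ with $\kappa(u)\neq0$, and lift $\theta(u)$ to
an element $N'+\beta+\cdots$ of the Lie algebra of this centralizer. Here
$N'\in\p^0$ and $\beta\in\ghat^{-1}$. Then $[N',N]=0$, so $N'$ is a multiple of
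$N$. Subtracting a multiple of $\log\gamma$, we may assume that $N'=0$. Then
$[\beta,N]=0$, contrary to Lemma~\ref{lem:commute}.
\end{proof}

\subsection{Graded sections}
\label{sec:graded}

From now on the variation is $\ge2$. Suppose that $\sigma$ is a {\em graded}
section, that is, a $\Gm$-equivariant one. Then $\O(\cGhat/\sigma\cG)$ is an
algebra in the category of graded ind-$\cGhat$-modules, and its restriction to
$\cP$ is $\O(\cP)$. Let $\A$ be the corresponding filtered algebra with
connection on $X$. On $C_\Kbar$, the algebra $\Gr_F\A$ with its relative Higgs
field is $\B$.

Choose a transcendence basis $t_1,\dots,t_d$ of $K/\C$, with dual derivations
$\partial_i$. Order it so that $\kappa(\partial_1)$ and $\kappa(\partial_2)$ are
linearly independent. Set $k=\C(t_3,\dots,t_d)$ and $\Omega=\Omega^1_{K/k}$. By
Lemma~\ref{lem:acyclic} and Theorem~\ref{thm:point}, there are a point $x\in
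C(K)$ and an augmentation $z$ of $\A$ over $x$ that kills $F^1$ and is
horizontal relative to $k$.

Let $\cG$ act on $\p$ through $\sigma$, and let $\p_K$ be the generic fiber of
the associated filtered flat pro-bundle on $S$. Right translation on
$\cGhat/\sigma\cG=\cP$ gives an action of $\p_K$ on $\A|_C$ by $\O_C$-linear
derivations. This action is compatible with the filtrations and connections. It
makes $\Spec x^\ast\A$ a torsor, which is trivialized by $z$. So $\gamma\mapsto
z\circ\gamma$ identifies $\p_K$ with the space of $K$-linear $z$-derivations
$x^\ast\A\to K$. This identification is horizontal relative to $k$, and it takes
$F^{-j}\p_K$ to the derivations that kill $F^{j+1}$.

Write $\p_K^{-j}=\Gr_F^{-j}\p_K$. For $v\in T_xC$, the map $z\circ\nabla_v$ on
$F^1/F^2$ defines an element $m_v$ of $\p_K^{-1}$. The $m_v$ form a line
$\mathfrak m$, because $\B_1\to\B_0\otimes\w$ is surjective.

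\begin{lemma}
\label{lem:koszul}
The kernel of $\Gr_F\nabla:\p_K^{<0}\to\p_K^{<0}\otimes\Omega$ is $\mathfrak m$.
For each $j\ge2$, the sequence
$$
\p_K^{-j+1}\to\p_K^{-j}\otimes\Omega\to\p_K^{-j-1}\otimes\ext^2\Omega
$$
is exact.
\end{lemma}

\begin{proof}
Let $B'$ be the fiber of $\Gr_F\A$ at the point $z$ of $\Spec\A_0$. It is the
graded coordinate ring of $\exp\p_K^{<0}$. The fiber of the Higgs complex at $z$
is the Koszul complex of the action of $\E_x^\ast$ on $B'$. The differential of
$x$ splits $\E_x^\ast$ as $\Omega^\ast\oplus T_xC$.

When $n\ge3$, Proposition~\ref{prop:two} shows that $\F_n$ is exact in positive
degrees. It is a bounded complex of flat $\A_0$-modules, so its fiber at $z$ is
also exact in positive degrees.

Let $v$ span $T_xC$, and let $B$ be its kernel on $B'$. There is $h\in B'_1$
with $vh=1$, so $B'=B[h]$ by Lemma~\ref{lem:slice}. The Koszul complex of $B'$
is therefore quasi-isomorphic to that of the $\Omega^\ast$-module $B$. For an
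$\Omega^\ast$-module $M$, denote the cohomology of $M\otimes\ext^\dot\Omega$ by
$H^\dot(M)$. Since $z$ is horizontal, $B_+=\bigoplus_{n\ge1}B_n$ is an
$\Omega^\ast$-submodule of $B$. The exactness above says that $H^2(B_+)=0$ and
that $H^1(B_+)$ is represented by cochains with values in $B_1$.

The functor $H^2$ is right exact, and $B_+$ is a union of iterated extensions of
trivial modules. So $H^2(B_+\otimes B_+)=0$, and hence $H^2(B_+^2)=0$. Set
$V=B_+/B_+^2$. It follows that $H^2(V)=0$ and that $H^1(B_+)\to H^1(V)$ is
surjective. Thus $H^1(V)$ is represented by cochains with values in $V_1$.

Finally, $V$ is dual to $\p_K^{<0}/\mathfrak m$, and $H^i(V)$ is dual to
$H^{2-i}(V^\ast)$. The line $\mathfrak m$ is killed by $\Omega^\ast$, because
$v$ commutes with $\Omega^\ast$ and $z$ is horizontal. The lemma follows.
\end{proof}

Set $\p'_K=\bigcup_jF^{-j}\p_K$.

\begin{lemma}
\label{lem:derham}
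The de~Rham complex $\p'_K\otimes\Omega^\dot_{K/k}$ is exact in degrees $0$ and
$1$.
\end{lemma}

\begin{proof}
Let $D=K[\e]/(\e^2)$. For $v\in T_xC$, the integrable connection on $\A$ gives a
horizontal isomorphism of algebras $(x+\e v)^\ast\A\cong x^\ast\A\otimes D$.
Under it, the augmentation $z+\e\gamma$ over $x$, where $\gamma\in\p_K$,
corresponds to the augmentation
\begin{equation}
\label{eqn:taylor}
a\mapsto z(a)+\e\big(\gamma(a)+z(\nabla_va)\big)
\end{equation}
over $x+\e v$. This vanishes on $F^1$ if and only if $\gamma\in F^{-1}\p_K$ and
the class of $\gamma$ in $\p_K^{-1}$ is $-m_v$.

Suppose that $\gamma\in\p'_K$ is horizontal. By Lemma~\ref{lem:koszul}, it lies
in $F^{-1}$ and its class is $-m_v$ for some $v$. So (\ref{eqn:taylor}) is a
horizontal augmentation of $\A\otimes D$ that kills $F^1$. By the uniqueness in
Theorem~\ref{thm:point}, it equals $z$. Hence $v=0$ and $\gamma=0$.

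Suppose that $\xi\in\p'_K\otimes\Omega$ is closed. By Lemma~\ref{lem:koszul}, we
may subtract exact forms until $\xi$ takes values in $F^{-1}$. Then
$\nabla+\e\xi$ is an integrable connection on $\A\otimes D$ that satisfies the
hypotheses of Theorem~\ref{thm:point}. Its horizontal augmentation reduces to
$z$ modulo $\e$, so it has the form (\ref{eqn:taylor}) with $\gamma\in
F^{-1}\p_K$. The condition that $z+\e\gamma$ be horizontal for $\nabla+\e\xi$ is
$\nabla\gamma=\xi$.
\end{proof}

\begin{proposition}
\label{prop:graded}
Every graded section $\sigma$ is conjugate to $\sigma_x$ for some $x\in X(S)$.
For the action of $\G$ on $\p$ through $\sigma$, we have
$H^0(\G,\p)=H^1(\G,\p)=0$.
\end{proposition}

\begin{proof}
For $i\ge3$, the map $\partial_i\circ z-z\circ\nabla_{\partial_i}$ is a
$K$-linear $z$-derivation of $x^\ast\A$ that kills $F^2$. It is thus an element
of $F^{-1}\p_K$. It is horizontal relative to $k$ because the connection is
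flat, so it vanishes by Lemma~\ref{lem:derham}. Therefore $z$ is horizontal
relative to $\C$. A horizontal rational section of a flat bundle on $S$ has no
poles. So $z$ gives a point of $\cGhat/\sigma\cG=\cP$ that is fixed by
$\sigma_x(\G)$. That is, $\sigma$ and $\sigma_x$ are conjugate.

The homogeneous components of an invariant element of $\p$ are invariant, and
they define horizontal elements of $\p'_K$. So $H^0(\G,\p)=0$.

A cocycle $\G\to\p$ extends to $\cG$, where it is a sum of homogeneous cocycles.
Each of these defines a graded extension of $\C$ by $\p$, and hence a closed
form $\xi=\sum\xi_i\,dt_i$ with values in $\p'_K$. By Lemma~\ref{lem:derham}, we
may subtract an exact form to arrange that $\xi_1=\xi_2=0$. The remaining
$\xi_i$ are then horizontal relative to $k$, so they vanish too. The extension
thus has a horizontal splitting. So each homogeneous cocycle is the coboundary
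of an element of $\p$ of the same degree. The sum of these elements converges in
$\p=\prod\p^{-j}$, and $H^1(\G,\p)=0$.
\end{proof}

\subsection{Computation of the non-abelian cohomology}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:unipotent}]
First take $E=\C$. Let $\sigma$ be a normalized section. By
Proposition~\ref{prop:sign},
$$
\sigma=\sigma^0+\sigma^{-1}+\sigma^{-2}+\cdots.
$$
The leading term $\sigma^0$ is a Lie algebra homomorphism, so it defines a
graded section. If $\sigma^{-j}$ is the next non-zero term, then it is an
$R$-equivariant cocycle for the action of $\u$ on $\p$ through $\sigma^0$. By
Proposition~\ref{prop:graded}, it is the coboundary of an $R$-invariant element
$\gamma$ of $\p^{-j}$. Conjugation by $\exp(\pm\gamma)$ removes this term and
does not change $\sigma^0$. Since $\p^{-j}\subseteq L^j\p$, the product of these
conjugations converges. So $\sigma$ is conjugate to $\sigma^0$, and hence to
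some $\sigma_x$. Proposition~\ref{prop:graded} also gives the vanishing of $H^0$
and $H^1$.

To prove injectivity, suppose that $\sigma_x$ and $\sigma_{x'}$ are conjugate.
Place the base point of $X$ on the section $x$. Then $\sigma_x$ commutes with
the action of $\M$ in (\ref{eqn:semidirect}). So the algebra $\A$ attached to
$\sigma_x$ underlies an ind-variation of mixed Hodge structure on $X$, and
$x'^\ast\A$ corresponds to an algebra with an action of the group $\T$ of $S$.
This algebra has a $\cG$-invariant augmentation, which is unique because
$H^0(\G,\p)=0$. Since $\cG$ is normal in $\T$, the augmentation is
$\T$-invariant. It therefore kills $F^1$. The same is true with $x$ in place of
$x'$, so $x'=x$ by the uniqueness in Theorem~\ref{thm:point}.

Now let $E$ be arbitrary. A splitting, or a conjugacy between two splittings, is
defined over a countable subfield $E_0$, which we embed in $\C$. So injectivity
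follows from the complex case. A splitting over $E_0$ is conjugate to some
$\sigma_x$ by a unique element of $\cP(\C)$. This element is fixed by
$\Aut(\C/E_0)$, so it lies in $\cP(E_0)$. The vanishing of $H^0$ and $H^1$ does
not depend on the coefficient field.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
Since $\G$ is finitely generated, the splittings modulo $L^n$ are the points of
a complex affine variety. Those that are not conjugate modulo $L^m$ to any
$\sigma_x$ form a constructible subset $Z_n$. As $\C$ is uncountable, an inverse
sequence of non-empty constructible sets has non-empty limit. The limit of the
$Z_n$ is empty by Theorem~\ref{thm:unipotent}, so some $Z_n$ is empty.
\end{proof}

\subsection{Profinite sections}

In this subsection $\pi_1$ is the \'etale fundamental group. Let $X\to S$ be a
smooth projective family of curves of genus $\ge2$ over a smooth variety over an
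algebraically closed field $k$. Since $\Delta$ has trivial center, there is an
exact sequence
$$
1\to\Delta\to\Pi_X\to\pi_1(S)\to1.
$$
It is unchanged by an extension of algebraically closed ground fields. So is the
finite set $X(S)$, when the variation is positive. Assertions about these
objects may therefore be checked when $k=\C$. In that case, for each
$\ell\in\Sigma$, the map $\Delta\to\cP(\Ql)$ takes sections of $\Pi_X$ to
splittings of (\ref{eqn:extn}) over $\Ql$.

An open subgroup of $\Pi_X$ defines a family of curves $Y\to S'$, with $Y$
finite \'etale over $X$. It has the same variation as $X\to S$, because pullback
is injective on $H^1$ of the tangent sheaf.

\begin{lemma}
\label{lem:central}
Suppose that the variation is $\ge1$. If the centralizer of $\gamma\in\Delta$ in
$\Pi_X$ has open image in $\pi_1(S)$, then $\gamma=1$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\neq1$. Choose an open normal subgroup $\Delta''$ of
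$\Delta$ that does not contain $\gamma$, and set
$\Delta'=\langle\gamma\rangle\Delta''$. The abelianization of $\Delta'$ is
torsion free and $\gamma$ is non-trivial in it. So $\gamma$ has non-zero image
in $H_1(\Delta',\Ql)$ for some $\ell\in\Sigma$. Choose an open subgroup of
$\Pi_X$ that meets $\Delta$ in $\Delta'$, and let $Y\to S'$ be the corresponding
family. After replacing $S'$ by a finite covering, the centralizer of $\gamma$
in $\Pi_Y$ surjects onto $\pi_1(S')$. Embedding $\Ql$ in $\C$, we obtain a
contradiction to Proposition~\ref{prop:class}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:section}]
Let $s$ be a section. Fix a decreasing sequence of open characteristic subgroups
$\Delta_n$ of $\Delta$ with trivial intersection.

{\em Step 1: $C$ is projective and $k$ is algebraically closed.} Choose a model
$X\to S$ whose Kodaira--Spencer map has rank $\ge2$ at every point. We claim
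that the homomorphism $G_K\to\Pi_X$ defined by $s$ factors through $\pi_1(S)$.

Let $T$ be a prime divisor of $S$. Its inertia group $I$ is central in its
decomposition group, because $k$ is algebraically closed of characteristic zero.
So $s(I)$ is a subgroup of $\Delta$ that commutes with the image of the
decomposition group. This group surjects onto the fundamental group of the
smooth locus of $T$, and the family has positive variation over that locus.
Lemma~\ref{lem:central} gives $s(I)=1$. The claim follows by purity of the
branch locus.

The open subgroups $\Delta_n\,s(\pi_1(S))$ of $\Pi_X$ define a tower of families
$Y_n\to S$ of variation $\ge2$. Each $\Pi_{Y_n}\to\pi_1(S)$ has a section, so
$Y_n(S)$ is non-empty by Theorem~\ref{thm:unipotent}. These sets are finite, so
their inverse limit is non-empty. An element of the limit lies over a point
$x\in X(S)$ whose section is conjugate to $s$. The point $x$ is unique by the
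injectivity in Theorem~\ref{thm:unipotent}.

{\em Step 2: $C$ is projective and $k$ is arbitrary.} Let $G'$ be the normal
subgroup $G_{K\kbar}$ of $G_K$. By Step 1, the restriction of $s$ to $G'$ comes
from a unique $x\in C(K\kbar)$. The class of this restriction is
$G_K$-invariant, so $x\in C(K)$. After conjugating, we may assume that $s$
agrees on $G'$ with the section $s_x$ of $x$. For $g\in G_K$, the element
$s(g)^{-1}s_x(g)$ of $\Delta$ then centralizes $s(G')$. It is trivial by
Lemma~\ref{lem:central}, so $s=s_x$. This proves (1).

{\em Step 3: $C$ is affine.} Let $\overline{Y}_n$ be the smooth completion of
the covering of $C$ defined by $\Delta_n\,s(G_K)$. For large $n$ it has genus
$\ge2$. Geometrically, it is a Galois covering of the completion of $C$,
branched exactly at the cusps. The automorphisms of a curve of genus $\ge2$ are
defined over every algebraically closed field of definition of the curve. So
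$C_\Kbar$ is defined over every such field for $\overline{Y}_n$, and
$\overline{Y}_n$ has variation $\ge2$.

The section $s$ induces a section for $\overline{Y}_n$. By (1), the finite sets
$\overline{Y}_n(K)$ are non-empty. A point of their inverse limit gives a
decomposition group of a rational point that contains $s(G_K)$. Any rational
point with this property lifts to a point of $\overline{Y}_n(K)$ that defines
the induced section. So it is unique by (1).
\end{proof}

\section{Relation to Earlier Work}
\label{sec:relation}

The non-abelian cohomology of \cite{hain:nab} is defined in terms of weighted
completions. Theorem~\ref{thm:unipotent} computes it as well. Suppose that $X\to
S$ is defined over a subfield $k$ of $\C$, with $S$ geometrically connected.
Assume that the Zariski closure of the $\ell$-adic monodromy of the \'etale
fundamental group $\pi_1(S)$ is reductive and contains the scalars. This holds,
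for example, when $k$ is finitely generated over $\Q$. The weighted completions
of $\pi_1(X)$ and $\pi_1(S)$ then form an extension
$$
1\to\cP\to\cGhat^w\to\cG^w\to1
$$
of proalgebraic $\Ql$-groups \cite{hain:rat-pts}. For a field $E\supseteq\Ql$,
the set $\Hnab^1(\cG^w,\cP)(E)$ consists of the $\cP(E)$-conjugacy classes of
its sections over $E$.

\begin{proposition}
\label{prop:weighted}
If the variation is $\ge2$, then $X(S)\to\Hnab^1(\cG^w,\cP)(E)$ is a bijection
for every field $E\supseteq\Ql$.
\end{proposition}

\begin{proof}
A section $\sigma$ restricts to a splitting of (\ref{eqn:extn}). After
conjugation, this splitting equals $\sigma_x$ for a unique $x\in
X(S_\C)=X(S_\kbar)$. The two agree on the normal subgroup $\pi_1(S_\kbar)$ of
$\pi_1(S)$, whose image lies in the Zariski closure of that of $\G$. Since
$H^0(\G,\p)=0$, the argument of Step 2 above shows that $x$ is defined over $k$
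and that $\sigma=\sigma_x$ on $\pi_1(S)$. This group is Zariski dense in
$\cG^w$.
\end{proof}

This is the analogue over function fields of Kim's conjecture \cite{bdckw} that
Selmer varieties cut out the rational points. Here no local conditions are
needed.

The closest earlier results concern generic curves. Hain \cite{hain:rat-pts}
proved the section conjecture for the generic curve of genus $\ge5$, and its
unipotent form for generic pointed curves of genus $\ge5$. He assumed that the
$\ell$-adic cyclotomic character of $k$ has infinite image. Li, Litt, Salter and
Srinivasan \cite{llss} treated the generic unpointed curve of genus $\ge3$. Luo
and Watanabe \cite{luo-watanabe} recently proved the profinite and pro-$\ell$
forms for generic pointed curves of genus $\ge3$ when $k$ is finitely generated
over $\Q$. They have also treated certain constant curves over function fields
of their powers \cite{luo-watanabe:powers}. Theorem~\ref{thm:section} applies to
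the generic curve of every genus $\ge2$, over every finitely generated extension
of its field of definition and with any field of constants. It also applies to
the restriction of the universal curve to every surface in moduli.

Sa\"idi \cite{saidi} and Bresciani \cite{bresciani} obtained results over
finitely generated fields that are conditional on the section conjecture over
number fields. A proof of the section conjecture over $p$-adic fields has been
announced in \cite{openai}; we do not use it. Topological and Hodge theoretic
analogues of the anabelian conjectures are studied by Xu \cite{xu} and Wang
\cite{wang}.

Several ideas used above come from other work. The reduction to graded sections
is modelled on \cite{hain:nab}. There the cocharacter is central and every
section is conjugate to a graded one for formal reasons, whereas here this takes
Propositions~\ref{prop:sign} and~\ref{prop:graded}. Passing to a limit under the
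Hodge $\Gm$-action is Simpson's technique \cite{simpson}. The affine bundle in
Lemma~\ref{lem:one} is the one in Grauert's proof of the geometric Mordell
conjecture \cite{grauert}. Recovering a point from a linear functional on the
differentials of a tower of coverings is a theme of Mochizuki's work
\cite{mochizuki}. The limit argument in the proof of Theorem~\ref{thm:section}
is due to Nakamura and Tamagawa \cite{tamagawa}.

\appendix

\section{Locally Nilpotent Derivations}

The following form of the slice theorem is well known. We include the proof, as
it is used above for modules as well as for algebras.

\begin{lemma}
\label{lem:slice}
Let $N_1,\dots,N_r$ be commuting, locally nilpotent derivations of a commutative
$\Q$-algebra $B$. Suppose that there are $h_1,\dots,h_r\in B$ with
$N_ih_j=\delta_{ij}$. Let $M$ be a $B$-module on which the $N_i$ act as
commuting, locally nilpotent operators that satisfy the Leibniz rule, and let
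$M_0$ be their common kernel. Then
$$
M=M_0[h_1,\dots,h_r],
$$
where $N_i$ acts as $\partial/\partial h_i$. In particular, each $N_i$ is
surjective on $M$, and the Koszul complex of $N_1,\dots,N_r$ on $M$ is exact in
positive degrees.
\end{lemma}

\begin{proof}
By induction we may assume that $r=1$. The operator
$\pi=\sum_{n\ge0}(-h)^nN^n/n!$ is a projection of $M$ onto $M_0$, and
$$
m=\sum_{n\ge0}\frac{h^n}{n!}\,\pi(N^nm)
$$
for all $m\in M$. Applying powers of $N$ shows that an expansion of $m$ as a
polynomial in $h$ with coefficients in $M_0$ is unique. The last assertion is
the polynomial Poincar\'e lemma.
\end{proof}

\end{document}
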